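\documentclass[10pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ess}{\mathrm{ess}}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Uniform rectifiability, essential norms, and compactness of the double-layer operator on rough domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The double-layer operator $D$ is bounded on $L^2(\Gamma)$ if the boundary $\Gamma$ of an Ahlfors regular domain in $\R^d$ is uniformly rectifiable, and compact if the unit normal has vanishing mean oscillation. The known converses assume control of all the Riesz transforms on $\Gamma$, or of their commutators with the normal. We decide whether $D$ alone suffices. Boundedness of $D$ implies uniform rectifiability for $d=2$, but for no $d\geq3$: we give counterexamples, built from stacks of thin pages, with $\|D\|$ arbitrarily close to $1/2$. This value is critical, because an essential norm $<1/2$ forces uniform rectifiability in every dimension. Finally, we show that $D$ is compact if and only if the normal has vanishing mean oscillation. On every uniformly rectifiable boundary, in particular every Lipschitz boundary, the essential norm of $D$ is comparable to the mean oscillation of the normal at small scales.
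\end{abstract}

\section{Introduction}

The double-layer operator turns the Dirichlet and Neumann problems for Laplace's equation into integral equations of the second kind. Much work has gone into deducing properties of this operator from the geometry of the boundary (e.g., \cite{FJR,CMM,Ve,HMT,M5}). This paper concerns the reverse implications. We first fix the setting.

Let $d\geq2$, let $\Omega_-\subset\R^d$ be a non-empty bounded open set with boundary $\Gamma$, and put $\Omega_+:=\R^d\setminus\overline{\Omega_-}$. Write $\sigma$ for $(d-1)$-dimensional Hausdorff measure on $\Gamma$, and $\Delta_r(x):=\Gamma\cap B_r(x)$. We always assume that $\Omega_-$ is an \emph{Ahlfors regular domain} in the sense of \cite{HMT}. That is, for some $A\geq1$,
\begin{equation}\label{eq:AR}
A^{-1}r^{d-1}\leq\sigma(\Delta_r(x))\leq Ar^{d-1},\qquad x\in\Gamma,\quad 0<r\leq\diam\Gamma,
\end{equation}
and almost every point of $\Gamma$ lies in the reduced boundary of $\Omega_-$. The outward unit normal $n$ then exists almost everywhere, and the divergence theorem holds.

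Fix a smooth non-decreasing $\psi$ with $\psi=0$ on $[0,1]$ and $\psi=1$ on $[2,\infty)$. With $c_d$ the area of the unit sphere, put
\[
K(z):=\frac{z}{c_d|z|^d},\qquad K_\epsilon(z):=\psi(|z|/\epsilon)K(z),\qquad
D_\epsilon\phi(x):=\int_\Gamma K_\epsilon(x-y)\cdot n(y)\,\phi(y)\,d\sigma(y).
\]
As usual, we say that \emph{$D$ is bounded} if the $D_\epsilon$ are uniformly bounded on $L^2(\Gamma)$. They then converge strongly as $\epsilon\to0$ (Lemma \ref{lem:green}), and the limit is the \emph{double-layer operator} $D$. Its essential norm $\|D\|_\ess$ is its distance from the compact operators. Sharp truncations give the same notion of boundedness, since they differ from $D_\epsilon$ by operators dominated by the maximal function. The \emph{Riesz transforms} $R_j$ are defined similarly, with kernels the components of $K(x-y)$.

Two geometric notions appear in our results. First, $\Gamma$ is \emph{uniformly rectifiable} if a fixed proportion of every $\Delta_r(x)$, $r\leq\diam\Gamma$, is covered by the image of a ball of radius $r$ in $\R^{d-1}$ under a map with fixed Lipschitz constant \cite{DS}. Second, writing $n_\Delta$ for the mean of $n$ over $\Delta$, let
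\[
\omega(\delta):=\sup_{x\in\Gamma,\ 0<r\leq\delta}\Big(\fint_{\Delta_r(x)}|n-n_{\Delta_r(x)}|^2\,d\sigma\Big)^{1/2},
\qquad \omega_0:=\lim_{\delta\to0}\omega(\delta).
\]
Thus $\omega_0=0$ means that $n$ has vanishing mean oscillation, $n\in\mathrm{VMO}(\Gamma)$. The closest earlier results are the following.

\begin{itemize}
\item[(i)] If $\Gamma$ is uniformly rectifiable then the $R_j$, and hence $D$, are bounded \cite{CMM,Da}. The David--Semmes problem asks for the converse for the $R_j$. It was solved affirmatively by Mattila, Melnikov, and Verdera \cite{MMV} for $d=2$, and by Nazarov, Tolsa, and Volberg \cite{NTV} for $d\geq3$.
\item[(ii)] $D$ is compact if $\Gamma$ is $C^1$ \cite{FJR}, and more generally if $n\in\mathrm{VMO}(\Gamma)$ \cite{Ho,HMT,M5}. Hofmann, Mitrea, and Taylor \cite{HMT} proved a converse, under a two-sided local John condition: $n\in\mathrm{VMO}(\Gamma)$ if $D$ \emph{and all the commutators} $[n_j,R_k]$ are compact. The quantitative converses in \cite{M5} also use these commutators. Semmes \cite{Se} had earlier characterised flatness through the Clifford--Cauchy operator, of which $D$ is one component.
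\item[(iii)] Lower bounds on $\|D\|_\ess$ are known for particular boundaries. Chandler-Wilde and Spence \cite{CWS} showed that it can be arbitrarily large on Lipschitz polyhedra. Colbrook and Sadeghi \cite{CS} recently showed that even the essential spectral radius can exceed $1/2$ on a Lipschitz domain.
\end{itemize}

\subsection{The questions we address}

The operator $D\phi=\sum_jR_j(n_j\phi)$ is a single scalar combination of the Riesz transforms, and it vanishes on flat boundaries. The converses in (i) and (ii) therefore leave open how much geometry $D$ itself detects. As far as we are aware, none of the following questions has been answered.

\begin{itemize}
\item[Q1.] (The David--Semmes problem for $D$.) If $D$ is bounded, must $\Gamma$ be uniformly rectifiable?
\item[Q2.] If not, does uniform rectifiability follow from the classical condition $\|D\|_\ess<1/2$, or from the Fredholm property of $\half I\pm D$?
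\item[Q3.] If $D$ is compact, must $n\in\mathrm{VMO}(\Gamma)$? More generally, is $\|D\|_\ess$ comparable to $\omega_0$?
\end{itemize}

\subsection{The main results and their consequences}

The answer to Q1 depends on the dimension.

\begin{theorem}[Answer to Q1]\label{thm:Q1}
(a) If $d=2$, then $D$ is bounded if and only if $\Gamma$ is uniformly rectifiable.

(b) For every $d\geq3$ and $\gamma>0$ there is a connected Ahlfors regular domain whose boundary is not uniformly rectifiable, but for which $D$ is bounded, with $\|D\|\leq1/2+\gamma$.
\end{theorem}

By \cite{NTV}, some Riesz transform is unbounded on each boundary in (b). The next result shows that the number $1/2$ there cannot be lowered.

\begin{theorem}[Answer to Q2]\label{thm:Q2}
Suppose that $D$ is bounded. If $\half I+D$ and $\half I-D$ are both Fredholm, in particular if $\|D\|_\ess<1/2$, then $\Gamma$ is uniformly rectifiable.
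\end{theorem}

Thus, for $d\geq3$, the condition $\|D\|_\ess<t$ implies uniform rectifiability for all Ahlfors regular domains exactly when $t\leq1/2$. Our last result answers Q3.

\begin{theorem}[Answer to Q3]\label{thm:Q3}
(a) If $D$ is bounded then $\omega_0\leq C_1\|D\|_\ess$, where $C_1$ depends only on $d$ and $A$.

(b) If $\Gamma$ is uniformly rectifiable then $\|D\|_\ess\leq C_2\,\omega_0$, where $C_2$ depends only on $d$, $A$, and the uniform rectifiability constants.

(c) $D$ is bounded and compact if and only if $n\in\mathrm{VMO}(\Gamma)$.
\end{theorem}

Part (a) and the ``only if'' in (c) remove the commutators, and all connectivity assumptions, from the converse in \cite{HMT}. To our knowledge they are new even for Lipschitz domains. A linear upper bound as in (b) goes back to Hofmann \cite{Ho} for graphs. The bounds for general uniformly rectifiable domains in \cite{M5} lose an iterated logarithm.

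Our proofs adapt the method of Chandler-Wilde and Spence \cite{CWS}. They reduce $D$, on an ``open book'' of thin pages or on a sawtooth, to a finite or Toeplitz matrix, and they pass to the essential norm by dilation and localisation. We use this method in three ways.
\begin{itemize}
\item[(a)] Their limit of ``closing the book'' has a counterpart on any boundary: wherever $\Omega_\pm$ is thin, $\pm1/2$ is an approximate eigenvalue (Lemma \ref{lem:closed}).
\item[(b)] On a book with thin parallel pages, $D$ sees only one Riesz kernel, and this kernel gives a block Toeplitz matrix with bounded symbol. We arrange the pages over a Cantor set, and let larger and larger books accumulate at a point (\S\ref{sec:Q1}).
\item[(c)] Localisation bounds $\|D\|_\ess$ from below by norms of compressions of $D$. We extract from these an operator of rank at most $d+1$ that measures the tilt of the normal (Lemma \ref{lem:rank}).
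\end{itemize}
Other borrowed ideas are credited where they are used.

\section{Localisation and closed books (proof of Theorem \ref{thm:Q2})}\label{sec:Q2}

This section collects the tools used throughout and then proves Theorem \ref{thm:Q2}. Unless we say otherwise, $c$, $C$, and $\Lambda$ are positive constants that depend only on $d$ and $A$ and may change between occurrences. Radii $r$ are assumed to satisfy $\Lambda r\leq\diam\Gamma$. We write $\cM$ for the Hardy--Littlewood maximal operator on $\Gamma$, and
\[
\chi_{x,r}(y):=\max\{0,\,1-|y-x|/r\}.
\]
Note that $K_\epsilon(z)=z\,q_\epsilon(z)$, where, uniformly in $\epsilon$,
\begin{equation}\label{eq:q}
|q_\epsilon(z)|\leq C|z|^{-d},\qquad|\nabla q_\epsilon(z)|\leq C|z|^{-d-1}.
\end{equation}

Call $\Omega_\pm$ \emph{thick} if, for some $\eta>0$, we have $|\Omega_\pm\cap B_r(x)|\geq\eta r^d$ for all $x\in\Gamma$ and all sufficiently small $r$. By \eqref{eq:AR}, the points of $B_r(x)$ within $tr$ of $\Gamma$ have volume at most $Ctr^d$. So thickness is the same as the corkscrew condition, that $\Omega_\pm\cap B_r(x)$ contains a ball of radius comparable to $r$. Put also
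\[
\beta(x,r):=\inf_\Pi\sup_{y\in\Delta_r(x)}\frac{\dist(y,\Pi)}{r},
\]
where $\Pi$ ranges over hyperplanes. We use the following known results.

\begin{theorem}\label{thm:known}
(a) \cite{Da,DS} Let $E\subset\R^N$ be uniformly rectifiable of dimension $d-1$, and let $k\in C^\infty(\R^N\setminus\{0\})$ be odd and homogeneous of degree $1-d$. Then the truncated operators with kernel $k(x-y)$ are uniformly bounded on $L^p(E)$, $1<p<\infty$. The bound depends only on $k$, $p$, and the constants of $E$.

(b) \cite{DS} If $\Gamma$ is uniformly rectifiable then, for each $\eta>0$, there is $C_\eta$ such that
\[
\int_0^R\sigma\big(\{x\in\Delta_R(x_0):\beta(x,r)>\eta\}\big)\frac{dr}r\leq C_\eta R^{d-1},\qquad x_0\in\Gamma,\quad R\leq\diam\Gamma.
\]

(c) \cite{DJ} If $\Omega_-$ and $\Omega_+$ are both thick, then $\Gamma$ is uniformly rectifiable.
\end{theorem}

\begin{lemma}[Green's formula]\label{lem:green}
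If $D$ is bounded then $D_\epsilon$ converges strongly as $\epsilon\to0$. For Lipschitz $\phi$ with compact support in $\R^d$,
\begin{equation}\label{eq:green}
(D\mp\half I)\phi(x)=\mp\int_{\Omega_\pm}K(x-y)\cdot\nabla\phi(y)\,dy\qquad\text{for almost all }x\in\Gamma.
\end{equation}
\end{lemma}

\begin{proof}
By the divergence theorem,
\[
D_\epsilon\phi(x)=\int_{\Omega_-}K_\epsilon(x-y)\cdot\nabla\phi(y)\,dy-\int_{\Omega_-}(\operatorname{div}K_\epsilon)(x-y)\,\phi(y)\,dy.
\]
Here $\operatorname{div}K_\epsilon$ is a non-negative radial approximate identity. So the last integral is bounded, and it tends to $\phi(x)/2$ on the reduced boundary. Hence $D_\epsilon\phi$ converges in $L^2(\Gamma)$, and \eqref{eq:green} holds with the lower signs. The upper signs follow from $\int_{\R^d}K(x-y)\cdot\nabla\phi(y)\,dy=\phi(x)$. Strong convergence follows by density.
\end{proof}

Let $P_{x,\delta}$ be multiplication by the indicator function of $\Delta_\delta(x)$, and put
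\[
\kappa(\delta):=\sup_{x\in\Gamma}\|P_{x,\delta}DP_{x,\delta}\|.
\]
The next lemma is one half of \cite[Theorem 3.2(a)]{CWS}, whose proof does not need $\Gamma$ to be Lipschitz.

\begin{lemma}[Localisation]\label{lem:loc}
If $D$ is bounded then $\lim_{\delta\to0}\kappa(\delta)\leq\|D\|_\ess$.
\end{lemma}

\begin{proof}
Choose unit vectors $\phi_j$, supported in balls of radius $1/j$, with $\|D\phi_j\|\geq\kappa(1/j)-1/j$. They converge weakly to zero, so every compact operator maps them to a null sequence.
\end{proof}

\begin{lemma}[Closed books]\label{lem:closed}
Suppose that $D$ is bounded, $x_0\in\Gamma$, and $|\Omega_\pm\cap B_r(x_0)|\leq\eta r^d$ with $\eta\leq1$. Then $\phi:=\chi_{x_0,r}$ satisfies $\|(D\mp\half I)\phi\|\leq C\eta^{1/d}\|\phi\|$.
\end{lemma}

\begin{proof}
By \eqref{eq:green},
\[
|(D\mp\half I)\phi(x)|\leq Cr^{-1}\int_{\Omega_\pm\cap B_r(x_0)}|x-y|^{1-d}\,dy.
\]
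The right-hand side is at most $C\eta^{1/d}$ for all $x$. It is at most $C\eta(r/|x-x_0|)^{d-1}$ when $|x-x_0|\geq2r$. Square, integrate over dyadic annuli using \eqref{eq:AR}, and note that $\|\phi\|^2\geq cr^{d-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Q2}]
If $\Omega_\pm$ is not thick, there are $x_j\in\Gamma$ and $r_j\to0$ with $r_j^{-d}|\Omega_\pm\cap B_{r_j}(x_j)|\to0$. The normalised functions $\chi_{x_j,r_j}$ converge weakly to zero. By Lemma \ref{lem:closed}, $D\mp\half I$ maps them to a null sequence, so it is not Fredholm. Under our hypothesis both $\Omega_-$ and $\Omega_+$ are therefore thick, and Theorem \ref{thm:known}(c) applies.
\end{proof}

\section{Boundedness of the double-layer operator and uniform rectifiability (proof of Theorem \ref{thm:Q1})}\label{sec:Q1}

We treat the plane in \S\ref{sec:2d}. For $d\geq3$ we estimate $D$ on one page in \S\ref{sec:page} and on a book in \S\ref{sec:book}, and we assemble the books in \S\ref{sec:glue}.

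\subsection{Proof of Theorem \ref{thm:Q1} in the 2-d case}\label{sec:2d}

The argument is a variant of the symmetrisation of Melnikov and Verdera \cite{MV}, which also shows that the real part of the Cauchy kernel controls the whole kernel (see \cite{CMPT}). Identify $\R^2$ with $\mathbb C$. For a finite measure $\mu$ with $\mu(B_r(z))\leq Cr$ for all $z$ and $r$, put
\[
\cC_{\mu,\epsilon}\phi(y):=\int_{|x-y|>\epsilon}\frac{\phi(x)}{x-y}\,d\mu(x).
\]
Call $\mu$ \emph{good} if these operators are uniformly bounded on $L^2(\mu)$. We use three facts.
\begin{itemize}
\item $\mu$ is good if $\int_Q|\cC_{\mu,\epsilon}1_Q|^2d\mu\leq C\mu(Q)$ for all squares $Q$ and all $\epsilon$ (the $T1$ theorem \cite[Chapter 3]{To}).
\item A sum of two good measures is good \cite[Chapter 2]{To}.
\item If $\sigma$ is good then $\Gamma$ is uniformly rectifiable \cite{MMV}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:Q1}(a)]
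The ``if'' part is Theorem \ref{thm:known}(a). Conversely, suppose that $D$ is bounded. Let $F\subset\Gamma$ be a Borel set and put $g:=\cC_{\sigma,\epsilon}1_F$. The adjoint of the sharply truncated double-layer operator maps $1_F$ to $\operatorname{Re}(ng)/2\pi$. So, with $B$ independent of $F$ and $\epsilon$,
\begin{equation}\label{eq:Re}
\|\operatorname{Re}(ng)\|_{L^2(F)}\leq B\,\sigma(F)^{1/2}.
\end{equation}

Next, $\int_Fg^2\,d\sigma$ is the integral of $(x-y)^{-1}(z-y)^{-1}$ over those $(x,y,z)\in F^3$ with $|x-y|>\epsilon$ and $|z-y|>\epsilon$. The cyclic sum of this integrand is zero, so the part with $|x-z|>\epsilon$ contributes nothing. On the remaining part $|z-y|\geq|x-y|/2$. By \eqref{eq:AR} it follows that $|\int_Fg^2\,d\sigma|\leq C\sigma(F)$.

Partition $\Gamma$, up to a null set, into finitely many Borel sets $E$, on each of which $|n-e|\leq1/2$ for some $e$ with $|e|=1$. For $F\subset E$, the identity $2(\operatorname{Re}(eg))^2=|g|^2+\operatorname{Re}(e^2g^2)$ and \eqref{eq:Re} give
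\[
2^{-1/2}\|g\|_{L^2(F)}-C\sigma(F)^{1/2}\leq\|\operatorname{Re}(eg)\|_{L^2(F)}\leq B\,\sigma(F)^{1/2}+\half\|g\|_{L^2(F)}.
\]
Since $2^{-1/2}>1/2$, we obtain $\|g\|^2_{L^2(F)}\leq C(1+B)^2\sigma(F)$. Taking $F=E\cap Q$ shows that each $\sigma|_E$ is good. Hence $\sigma$ is good and $\Gamma$ is uniformly rectifiable.
\end{proof}

\subsection{The norm of the double-layer operator on a thin page}\label{sec:page}

For the rest of \S\ref{sec:Q1} we take $d\geq3$ and write $x=(x',x_d)$. Constants depend only on $d$.

\begin{definition}[The page $L_\theta$]
For $0<\theta\leq1/2$ let $f(x'):=\theta(1-|x'|^2)$ and
\[
L_\theta:=\{x:|x'|<1,\ |x_d|<f(x')\}\subset B_1(0).
\]
\end{definition}

The normal on $\partial L_\theta$ satisfies $|n'|\leq2\theta$.

\begin{lemma}\label{lem:page}
The operator on $L^2(\partial L_\theta)$ with kernel $|K(x-y)\cdot n(y)|$ has norm at most $1/2+C\theta^{1/2}$.
\end{lemma}

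\begin{proof}
Parametrise the upper and lower faces by the unit ball in $\R^{d-1}$. The Jacobian $J$ lies in $[1,1+2\theta^2]$, so we may estimate norms using Lebesgue measure. Put $a:=|x'-y'|$. Since $f(y')+\nabla f(y')\cdot(x'-y')=f(x')+\theta a^2$,
\[
J(y')\,|(x-y)\cdot n(y)|=\begin{cases}\theta a^2&\text{if $x,y$ are on the same face},\\ 2f(x')+\theta a^2&\text{if they are on opposite faces}.\end{cases}
\]
The term $\theta a^2$ contributes a kernel at most $C\theta a^{2-d}$, which has norm at most $C\theta$ by Schur's test. It remains to bound the kernel $2f(x')/(c_d|x-y|^d)$ acting from one face to the other.

For $x,y$ on opposite faces, $|x-y|^2=a^2+(f(x')+f(y'))^2$. As $|f(x')-f(y')|\leq2\theta a$, we have
\[
(a^2+4f(x')^2)^{1/2}\leq(1+2\theta)|x-y|,
\]
and the same with $f(y')$ in place of $f(x')$. Also $f(x')\leq(f(x')f(y'))^{1/2}+(2\theta af(x'))^{1/2}$. Therefore
\[
\frac{2f(x')}{c_d|x-y|^d}\leq(1+2\theta)^d\big(p(x',y')\,p(y',x')\big)^{1/2}+\frac{C\theta^{1/2}f(x')^{1/2}}{(a+f(x'))^{d-1/2}},
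\]
where
\[
p(x',y'):=\frac{2f(x')}{c_d(a^2+4f(x')^2)^{d/2}}.
\]
This $p$ is half a Poisson kernel, so $\int_{\R^{d-1}}p(x',y')\,dy'=1/2$. By Cauchy--Schwarz, the kernel $(p(x',y')p(y',x'))^{1/2}$ has norm at most $1/2$. The last term is a decreasing function of $a$ whose integral in $y'$ is at most $C\theta^{1/2}$. It is therefore dominated by $C\theta^{1/2}$ times the maximal operator on $\R^{d-1}$.
\end{proof}

\subsection{Books over a Cantor set and their Toeplitz matrices}\label{sec:book}

\begin{definition}[The book $\cB_k$]
For $k\geq2$ let $I_k:=\{0,1,\dots,4^k-1\}$, and let $E_k\subset I_k$ consist of the integers whose base-$4$ digits are all $0$ or $3$. Put
\[
Z_k':=E_k^2\times I_k^{d-3},\qquad Z_k:=Z_k'\times I_k\subset\Z^d.
\]
Given $0<\rho\leq1/4$, let $\theta_k:=\rho^2/k$ and
\[
\cB_k:=\bigcup_{z\in Z_k}(z+\rho L_{\theta_k}).
\]
\end{definition}

The set $E_k^2$ is a dilate of the $k$th generation of the four-corner Cantor set. Counting digits gives, for $z=(z',z_d)\in Z_k$ and $R\geq1$,
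\begin{equation}\label{eq:count}
c\min\{R,4^k\}^{d-1}\leq\#(Z_k\cap B_R(z))\leq CR^{d-1},\qquad\#(Z_k'\cap B_R(z'))\leq CR^{d-2}.
\end{equation}
The pages have disjoint closures, and the boundary of each has area comparable to $\rho^{d-1}$.

Let $b$ be the last component of $K_\epsilon$, so that $b(0)=0$. The next lemma is a discrete form of a fact that we believe to be folklore: on the product of a regular set with a line, the Riesz transform in the direction of the line is bounded.

\begin{lemma}\label{lem:toeplitz}
The matrix $(b(z-w))_{z,w\in Z_k}$ has norm at most $C$, for all $k$ and $\epsilon$.
\end{lemma}

\begin{proof}
The matrix is a finite section of a block Toeplitz operator on $\ell^2(Z_k'\times\Z)$. The symbol of this operator is the matrix $(s_t(z'-w'))_{z',w'\in Z_k'}$, where
\[
s_t(v):=\sum_{m\in\Z}b(v,m)e^{imt},\qquad0<|t|\leq\pi.
\]
Since $d\geq3$, we have $|s_t(0)|\leq C$. Let $R:=|v|\geq1$. By \eqref{eq:q},
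\[
|b(v,m)|\leq C(R+|m|)^{1-d},\qquad|b(v,m+1)-b(v,m)|\leq C(R+|m|)^{-d}.
\]
As $b$ is odd in $m$ and $|\sin mt|\leq|mt|^{1/2}$, the first bound gives $|s_t(v)|\leq C|t|^{1/2}R^{5/2-d}$. Summation by parts and the second bound give $|s_t(v)|\leq C|t|^{-1}R^{1-d}$. Thus
\[
|s_t(v)|\leq CR^{2-d}\min\{(R|t|)^{1/2},(R|t|)^{-1}\}.
\]
By \eqref{eq:count}, every absolute row sum and column sum of the symbol is at most
\[
C+C\sum_{i\geq0}\min\{(2^i|t|)^{1/2},(2^i|t|)^{-1}\}\leq C.
\]
Schur's test bounds the symbol uniformly in $t$, which proves the lemma.
\end{proof}

\begin{lemma}\label{lem:book}
On $L^2(\partial\cB_k)$ we have $\|D_\epsilon\|\leq1/2+C\rho$, for all $k$ and $\epsilon$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:page} and dilation invariance, the part of $D_\epsilon$ that maps each page to itself has norm at most $1/2+C\rho$. Let $x$ and $y$ lie on the pages centred at $z$ and $w\neq z$. Then
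\[
K_\epsilon(x-y)\cdot n(y)=b(z-w)\,n_d(y)+O\big(\theta_k|z-w|^{1-d}+|z-w|^{-d}\big).
\]
By \eqref{eq:count}, $\sum_{w\neq z}|z-w|^{1-d}\leq Ck$ and $\sum_{w\neq z}|z-w|^{-d}\leq C$. Since $k\theta_k\leq1$, Schur's test shows that the error term has norm at most $C\rho^{d-1}$.

The main term is the operator $\phi\mapsto U^*MU(n_d\phi)$. Here $M$ is the matrix of Lemma \ref{lem:toeplitz}, and $U:L^2(\partial\cB_k)\to\ell^2(Z_k)$ integrates over the boundary of each page. As $\|U\|^2\leq C\rho^{d-1}$, this term also has norm at most $C\rho^{d-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Q1} for $d\geq3$}\label{sec:glue}

Let $e_1,\dots,e_d$ be the standard basis. Since $\cB_k\subset B_{\sqrt d\,4^k}(0)$, the rescaled books
\[
\widetilde\cB_k:=4^{-k}e_1+\frac{4^{-2k}}{4\sqrt d}\,\cB_k,\qquad k\geq2,
\]
lie in the balls $B_{4^{-k-1}}(4^{-k}e_1)$. Put $\Gamma_k:=\partial\widetilde\cB_k$. Then
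\begin{equation}\label{eq:sep}
c\rho^{d-1}\leq4^{k(d-1)}\sigma(\Gamma_k)\leq C\rho^{d-1},\qquad\dist(\Gamma_j,\Gamma_k)\geq c4^{-j}\quad(j<k).
\end{equation}
Let $\Omega_-$ be the open unit ball with the origin and the closures of all the $\widetilde\cB_k$ removed. Its boundary $\Gamma$ consists of the unit sphere, the origin, and the $\Gamma_k$.

\begin{proof}[Proof of Theorem \ref{thm:Q1}(b)]
\emph{$\Omega_-$ is a connected Ahlfors regular domain.} The closed pages are convex and lie in disjoint balls that accumulate only at the origin, so $\Omega_-$ is connected. Almost every point of $\Gamma$ lies on a smooth face with $\Omega_-$ on exactly one side.

Each $\partial\cB_k$ satisfies \eqref{eq:AR} with a constant depending only on $d$ and $\rho$. For $r\leq1$ this holds because each page is bounded by two Lipschitz graphs, and for $r\geq1$ it follows from \eqref{eq:count}. By \eqref{eq:sep}, a ball of radius $r$ meets at most one $\Gamma_j$ with $4^{-j}\geq Cr$, and all the $\Gamma_j$ with $4^{-j}<Cr$ have total area $O(r^{d-1})$. This gives the upper bound in \eqref{eq:AR} for $\Gamma$. For the lower bound, which is clear on the sphere, let $x\in\Gamma_k$. If $r\leq C4^{-k}$ we use the regularity of $\Gamma_k$. Otherwise, and also when $x=0$, the ball $B_r(x)$ contains a whole $\Gamma_j$ with $4^{-j}$ comparable to $r$.

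\emph{$D$ is bounded.} Write $D_\epsilon$ in blocks corresponding to the sphere and the $\Gamma_k$. On the sphere the untruncated kernel is symmetric, has one sign, and has integral $-1/2$, so that block has norm at most $1/2$. The diagonal block on $\Gamma_k$ has norm at most $1/2+C\rho$, by Lemma \ref{lem:book} and dilation invariance; reversing the normal only changes its sign.

By \eqref{eq:sep}, the blocks between $\Gamma_j$ and $\Gamma_k$ have Hilbert--Schmidt norm at most $C\rho^{d-1}2^{-|j-k|(d-1)}$. The blocks between the sphere and $\bigcup_k\Gamma_k$ have Hilbert--Schmidt norm at most $C\rho^{(d-1)/2}$. Hence $\|D_\epsilon\|\leq1/2+C\rho$ for all $\epsilon$. We choose $\rho$ so that $C\rho\leq\gamma$.

\emph{$\Gamma$ is not uniformly rectifiable.} Let $x\in\partial\cB_k$ and $0\leq i\leq k-2$. The pages of $\cB_k$ are translates of each other. So, for each $j\in\{1,\dots,d\}$, one of the points $x\pm3\cdot4^ie_j$ lies on $\partial\cB_k$. Every hyperplane is at distance at least $3\cdot4^i/(2\sqrt d)$ from $x$ or from one of these $d$ points. Thus, on $\partial\cB_k$, we have $\beta(x,r)\geq c$ for all $x$ and all $4\leq r\leq4^k$.

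Now rescale, and take $x_0\in\Gamma_k$ and $R=4^{-k}$. For $\eta=c/2$, the integral in Theorem \ref{thm:known}(b) is at least $(k-1)\sigma(\Gamma_k)$. By \eqref{eq:sep} this is not $O(R^{d-1})$ as $k\to\infty$.
\end{proof}

\section{The essential norm and the oscillation of the normal (proof of Theorem \ref{thm:Q3})}\label{sec:Q3}

We return to general $d\geq2$ and to the conventions of \S\ref{sec:Q2}. We prove the lower bound for $\|D\|_\ess$ in \S\ref{sec:lower} and the upper bound in \S\ref{sec:upper}.

\subsection{The lower bound}\label{sec:lower}

In this subsection $D$ is bounded. We first control the direction of $n$ up to sign, and then control the sign. The Fourier expansion in the next proof is Janson's device for commutators \cite{Ja}.

\begin{lemma}[A finite-rank test]\label{lem:rank}
Let $\Delta=\Delta_r(x_0)$ with $x_0\in\Gamma$, and let $\kappa=\kappa(\Lambda r)$. There are a unit vector $e$ and a hyperplane $\Pi$ such that
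\[
\fint_\Delta|n-(n\cdot e)e|^2\,d\sigma\leq C\kappa^2,\qquad\fint_\Delta\dist(x,\Pi)^2\,d\sigma(x)\leq C\kappa^2r^2.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:AR} there is $x_1\in\Gamma$ with $4r\leq|x_1-x_0|<8A^2r$. Put $\Delta':=\Delta_r(x_1)$. The operator from $L^2(\Delta)$ to $L^2(\Delta')$ with kernel $K(x-y)\cdot n(y)$ is a compression of $D$, and it has norm at most $\kappa$.

The function $|x-y|^d$ is smooth on $B_{3r/2}(x_1)\times B_{3r/2}(x_0)$. Multiplying by a cut-off and expanding in a Fourier series at scale $r$, we get
\[
|x-y|^d=r^d\sum_ia_iu_i(x)v_i(y)\quad\text{on }\Delta'\times\Delta,\qquad|u_i|=|v_i|=1,\quad\sum_i|a_i|\leq C.
\]
So the operator with kernel $(x-y)\cdot n(y)$ has norm at most $C\kappa r^d$. Its rank is at most $d+1$, so its Hilbert--Schmidt norm obeys the same bound. That is,
\[
\fint_\Delta\fint_{\Delta'}|(x-y)\cdot n(y)|^2\,d\sigma(x)\,d\sigma(y)\leq C\kappa^2r^2.
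\]
Let $\bar x$ be the centroid of $\Delta'$, and let $Q':=r^{-2}\fint_{\Delta'}(x-\bar x)(x-\bar x)^Td\sigma$ be its covariance matrix. The inner average above is at least $r^2n(y)^TQ'n(y)$. Hence
\begin{equation}\label{eq:cov}
\fint_\Delta n^TQ'n\,d\sigma\leq C\kappa^2.
\end{equation}

Suppose that two eigenvalues of $Q'$ are at most $t^2$, with $t\leq1$. By Chebyshev's inequality, half the measure of $\Delta'$ lies within $2tr$ of a $(d-2)$-plane. That part of $\Delta'$ is covered by $Ct^{2-d}$ balls of radius $tr$, so it has measure at most $Ctr^{d-1}$. Therefore $t\geq c$. If $e$ is a unit eigenvector for the least eigenvalue of $Q'$, it follows that $n^TQ'n\geq c|n-(n\cdot e)e|^2$. With \eqref{eq:cov}, this gives the first bound.

Exchanging $\Delta$ and $\Delta'$ in \eqref{eq:cov} shows that the least eigenvalue of the covariance matrix of $\Delta$ is at most $C\kappa^2$. This is the second bound.
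\end{proof}

Lemma \ref{lem:rank} cannot distinguish a single sheet from a closed book, on which $n$ takes both values $\pm e$. Lemma \ref{lem:closed} can. For $x\in\Gamma$ and $s>0$ put
\[
m(x,s):=s^{1-d}\int_\Gamma\chi_{x,s}\,n\,d\sigma=s^{1-d}\int_{\Omega_-}\nabla\chi_{x,s}\,dy.
\]

\begin{lemma}\label{lem:m}
There are $\kappa_0,c_0>0$, depending only on $d$ and $A$, such that $|m(x,s)|\geq c_0$ whenever $\kappa:=\kappa(\Lambda s)\leq\kappa_0$.
\end{lemma}

\begin{proof}
Let $\Pi$ be given by Lemma \ref{lem:rank} for $\Delta_{2s}(x)$. Suppose that $y\in\Delta_s(x)$ has $\dist(y,\Pi)\geq2ts$, with $t\leq1$. Integrating over $\Delta_{ts}(y)$ gives $t^{d+1}\leq C\kappa^2$. So, for small $\kappa$, the set $\Delta_s(x)$ lies within $\eta s$ of a hyperplane through $x$, where $\eta:=C\kappa^{2/(d+1)}$.

Outside this slab, $B_s(x)$ consists of two connected caps. Each lies in $\Omega_-$ or in $\Omega_+$. If both lay in the same one, Lemma \ref{lem:closed} would give, for $\phi=\chi_{x,s}$ and one choice of sign,
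\[
\half\|\phi\|\leq\|(D\mp\half I)\phi\|+\|P_{x,s}D\phi\|\leq(C\eta^{1/d}+\kappa)\|\phi\|.
\]
This is false for small $\kappa$. So, in $B_s(x)$, the set $\Omega_-$ differs from a half-space $H$ with $x\in\partial H$ by volume at most $C\eta s^d$. The vector $s^{1-d}\int_H\nabla\chi_{x,s}\,dy$ has a positive length depending only on $d$, and it differs from $m(x,s)$ by at most $C\eta$.
\end{proof}

\begin{proposition}\label{prop:lower}
$\omega(r)\leq C\kappa(\Lambda r)$.
\end{proposition}

\begin{proof}
Since $\kappa(\cdot)$ is non-decreasing, it suffices to bound the oscillation of $n$ on $\Delta:=\Delta_r(x_0)$. We may assume that $\kappa:=\kappa(\Lambda r)$ is small, because $\omega(r)\leq1$. For $x\in\Delta$ and $R\geq r$ we have $|m(x,R)-m(x_0,R)|\leq Cr/R$. Fix $R$, a constant multiple of $r$, so that this is at most $c_0/4$. Take $\Lambda$ large enough for Lemmas \ref{lem:rank} and \ref{lem:m} to apply at all radii up to $2R$.

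Let $e$ be given by Lemma \ref{lem:rank} for $\Delta_{2R}(x_0)$. Let $g:=|n-(n\cdot e)e|$ on that set and $g:=0$ elsewhere, so that $\|g\|^2\leq C\kappa^2r^{d-1}$. For $x\in\Delta$ and $s\leq R$, the component of $m(x,s)$ orthogonal to $e$ has length at most $C\fint_{\Delta_s(x)}g\,d\sigma$. For $(x,s)=(x_0,R)$ this is at most $C\kappa\leq c_0/2$. Replacing $e$ by $-e$ if necessary, we have $m(x_0,R)\cdot e\geq c_0/2$. Hence $m(x,R)\cdot e>0$ for all $x\in\Delta$.

Let $x\in\Delta$ be a Lebesgue point of $n$ with $n(x)\cdot e<0$. Then $m(x,s)\cdot e<0$ for small $s$. By continuity, $m(x,s)\cdot e=0$ for some $s<R$. Lemma \ref{lem:m} then gives $c_0\leq|m(x,s)|\leq C\cM g(x)$. By the maximal theorem,
\[
\sigma(\{x\in\Delta:n(x)\cdot e<0\})\leq C\|g\|^2.
\]
On the rest of $\Delta$ we have $|n-e|\leq\sqrt2\,g$. So $\fint_\Delta|n-e|^2d\sigma\leq C\kappa^2$, and replacing $e$ by $n_\Delta$ only decreases the left-hand side.
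\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Q3}(a)]
Let $r\to0$ in Proposition \ref{prop:lower} and use Lemma \ref{lem:loc}.
\end{proof}

\subsection{The upper bound}\label{sec:upper}

Estimates like the next one are due to Semmes \cite{Se}; see also \cite{HMT,M5}. We include a proof of the local form that we need.

\begin{lemma}[Height bound]\label{lem:height}
If $x\in\Gamma$ and $y\in\Delta_r(x)$, then $|(y-x)\cdot n_{\Delta_r(x)}|\leq C\omega(\Lambda r)\,r$. If $\omega_0=0$, then $\Omega_-$ and $\Omega_+$ are thick.
\end{lemma}

\begin{proof}
Take $\Lambda=3\sqrt d$. We may assume that $\omega:=\omega(\Lambda r)$ is small. For $z\in\Gamma$ and $s\leq3r$, let $e(z,s)$ be the unit vector in the direction of the mean of $n$ over $\Delta_{\sqrt d\,s}(z)$. The mean of $|n-e(z,s)|$ over that set is at most $2\omega$. We claim that there is $a(z,s)$, with $|a(z,s)|<s/4$, such that
\begin{equation}\label{eq:half}
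\int_{B_s(z)}|1_{\Omega_-}-1_H|\leq C\omega s^d,\qquad H:=\{w:(w-z)\cdot e(z,s)<a(z,s)\}.
\end{equation}

Normalise so that $z=0$, $s=1$, and $e(z,s)=e_d$. Put $u:=1_{\Omega_-}$ and $Q:=(-1,1)^d$. Since $\nabla u=-n\sigma$, the measures $|\nabla'u|$ and $(\partial_du)^+$ have mass at most $C\omega$ in $Q$. Let $v(w_d)$ be the mean of $u$ over the horizontal slice of $Q$ at height $w_d$. Poincar\'e's inequality on slices gives $\int_Q|u-v|\leq C\omega$. The positive variation of $v$ is at most $C\omega$, so $v$ is within $C\omega$ of a non-increasing function $\tilde v$.

Choose $a\in[-1,1]$ so that $\{\tilde v>1/2\}$ is $(-1,a)$ up to an endpoint. As $u$ takes only the values $0$ and $1$, we have $|1_H-\tilde v|\leq|u-\tilde v|$ almost everywhere in $Q$. This gives the bound in \eqref{eq:half}. If $|a|\geq1/4$ then $\int_H\partial_d\chi_{0,1/4}=0$. On the other hand,
\[
\int_{\Omega_-}\partial_d\chi_{0,1/4}=\int_\Gamma\chi_{0,1/4}\,n_d\,d\sigma\geq c-C\omega.
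\]
For small $\omega$ this contradicts the bound just proved, and the claim follows.

Now consider two half-spaces whose normals differ by $O(\omega)$ and whose boundaries meet $B_{R/2}(z)$. If they differ in $B_R(z)$ by volume $O(\omega R^d)$, then the signed distances from $z$ to their boundaries differ by $O(\omega R)$. Applying this to \eqref{eq:half} at radii $s$ and $s/2$, with $R=s/2$, gives $|a(z,s)-a(z,s/2)|\leq C\omega s$. Summing over dyadic scales gives $|a(z,s)|\leq C\omega s$. So \eqref{eq:half} holds with $a=0$, which implies the statement about thickness.

Finally, compare the half-spaces for $(x,3r)$ and $(y,2r)$, both with $a=0$, in the ball $B_{2r}(y)$. This gives $|(y-x)\cdot e(x,3r)|\leq C\omega r$. Since $|e(x,3r)-n_{\Delta_r(x)}|\leq C\omega$, the proof is complete.
\end{proof}

From now on $\Gamma$ is uniformly rectifiable, and constants may also depend on its uniform rectifiability constants. Fix a small $\delta$, a number $\epsilon<\delta$, and any $\omega>\omega(\Lambda\delta)$. Put
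\[
T:=D_\epsilon-D_\delta,\qquad q:=q_\epsilon-q_\delta.
\]
Then $q$ satisfies \eqref{eq:q} and vanishes for $|z|\geq2\delta$. We use the John--Nirenberg inequality on spaces of homogeneous type \cite{CW}, in the form
\begin{equation}\label{eq:JN}
\Big(\fint_{\Delta_s(x)}|n-n_{\Delta_s(x)}|^p\,d\sigma\Big)^{1/p}\leq C_p\,\omega,\qquad p<\infty,\quad s\leq20\delta.
\end{equation}

For a real Lipschitz function $h$, let $T_h$ be the Calder\'on commutator with kernel $(h(x)-h(y))q(x-y)$. Then
\begin{equation}\label{eq:calderon}
\|T_h\|_{L^{5/4}(\Gamma)\to L^{5/4}(\Gamma)}\leq C\operatorname{Lip}(h).
\end{equation}
To see this, suppose that $\operatorname{Lip}(h)\leq1$. The graph of $h$ over $\Gamma$ is uniformly rectifiable in $\R^{d+1}$. Apply Theorem \ref{thm:known}(a) on this graph to the kernel $t|z|^{-d}\zeta(t/|z|)$, where $\zeta$ is even, smooth, compactly supported, and equal to $1$ on $[-1,1]$. The change of truncation is controlled by $\cM$.

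\begin{lemma}\label{lem:local}
If $\Delta=\Delta_r(x_0)$ with $r\leq3\delta$, and $\phi$ vanishes outside $\Delta$, then
\[
\int_\Delta|T\phi|\,d\sigma\leq C\omega\,\sigma(\Delta)^{1/3}\|\phi\|_{L^{3/2}}.
\]
\end{lemma}

\begin{proof}
Put $\bar n:=n_\Delta$ and $h(x):=x\cdot\bar n$. With $x_i$ denoting the coordinate functions,
\[
T\phi=\sum_{i=1}^dT_{x_i}\big((n_i-\bar n_i)\phi\big)+T_h\phi.
\]
The sum obeys the required bound, by H\"older's inequality, \eqref{eq:calderon}, and \eqref{eq:JN} with $p=15/2$.

For the last term let $g:=\omega+\cM(|n-\bar n|1_{\Delta_{5r}(x_0)})$. Lemma \ref{lem:height}, applied to $\Delta_{2|x-y|}(x)$, gives
\[
|h(x)-h(y)|\leq Cg(x)|x-y|,\qquad x,y\in\Delta.
\]
For $j\geq0$ let $G_j:=\{x\in\Delta:2^j\omega\leq g(x)<2^{j+1}\omega\}$. By \eqref{eq:JN} with $p=15$ and the maximal theorem, $\sigma(G_j)\leq C2^{-15j}\sigma(\Delta)$. On $G_i\cup G_j$ the function $h$ has Lipschitz constant at most $C2^{i+j}\omega$. So it agrees there with a function on $\R^d$ having the same Lipschitz bound. By \eqref{eq:calderon} and H\"older's inequality,
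\[
\int_{G_i}|T_h(\phi1_{G_j})|\,d\sigma\leq C2^{i+j}\omega\,\sigma(G_i)^{1/5}\sigma(G_j)^{2/15}\|\phi\|_{L^{3/2}}
\leq C2^{-2i-j}\omega\,\sigma(\Delta)^{1/3}\|\phi\|_{L^{3/2}}.
\]
Summing over $i$ and $j$ completes the proof.
\end{proof}

To pass to $L^2$ we follow Str\"omberg's proof of the commutator theorem (see \cite{Ja}). Let $u^\#(x):=\sup_r\inf_a\fint_{\Delta_r(x)}|u-a|\,d\sigma$, the infimum being over constants $a$. The Fefferman--Stein inequality on spaces of homogeneous type (e.g., \cite{PS}) states that, for bounded $u$,
\begin{equation}\label{eq:FS}
\|u\|_{L^2}\leq C\|u^\#\|_{L^2}+C\sigma(\Gamma)^{1/2}\fint_\Gamma|u|\,d\sigma.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:Q3}(b) and (c)]
Let $\phi\in L^2(\Gamma)$ and put $N\phi:=(\cM|\phi|^{3/2})^{2/3}$, so that $\|N\phi\|\leq C\|\phi\|$. Fix $x_0\in\Gamma$, and write $\Delta_s$ for $\Delta_s(x_0)$. We show that
\begin{equation}\label{eq:sharp}
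(T\phi)^\#(x_0)\leq C\omega\,N\phi(x_0).
\end{equation}

If $r>\delta$, cover $\Delta_r$ by balls of radius $\delta$ whose triples have bounded overlap. On each such ball, $T\phi$ depends only on the values of $\phi$ on the triple. Lemma \ref{lem:local} and H\"older's inequality then give
\[
\fint_{\Delta_r}|T\phi|\,d\sigma\leq C\omega\Big(\fint_{\Delta_{4r}}|\phi|^{3/2}\,d\sigma\Big)^{2/3}.
\]
Taking $\Delta_r=\Gamma$, this also bounds the last term of \eqref{eq:FS}, for $u=T\phi$, by $C\omega\|\phi\|$.

If $r\leq\delta$, Lemma \ref{lem:local} bounds the mean of $|T(\phi1_{\Delta_{2r}})|$ over $\Delta_r$ by $C\omega N\phi(x_0)$. For the rest of $\phi$, let $x\in\Delta_r$ and $y\in\Delta_{2^{k+1}r}\setminus\Delta_{2^kr}$ with $k\geq1$. Only those $k$ with $2^kr\leq3\delta$ contribute. Put $\bar n:=n_{\Delta_r}$, and note that $|n_{\Delta_{2^{k+1}r}}-\bar n|\leq Ck\omega$. By Lemma \ref{lem:height},
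\[
|(x-x_0)\cdot n(y)|\leq Cr\big(\omega+|n(y)-\bar n|\big),\qquad|(x_0-y)\cdot n(y)|\leq C2^kr\big(k\omega+|n(y)-\bar n|\big).
\]
With \eqref{eq:q}, these bounds show that the kernel of $T$ at $(x,y)$ differs from its value at $(x_0,y)$ by at most
\[
C2^{-k}(2^kr)^{1-d}\big(k\omega+|n(y)-\bar n|\big).
\]
By H\"older's inequality and \eqref{eq:JN} with $p=3$, the function $T(\phi1_{\Gamma\setminus\Delta_{2r}})$ therefore differs on $\Delta_r$ from its value at $x_0$ by at most $C\sum_kk2^{-k}\omega\,N\phi(x_0)$. This proves \eqref{eq:sharp}.

Now \eqref{eq:FS} gives $\|D_\epsilon-D_\delta\|\leq C\omega$. Letting $\epsilon\to0$ and $\omega\downarrow\omega(\Lambda\delta)$, we obtain $\|D-D_\delta\|\leq C\omega(\Lambda\delta)$. The operator $D_\delta$ has a bounded kernel and so is compact. Letting $\delta\to0$ proves (b).

For (c), if $D$ is bounded and compact then $\omega_0=0$ by (a). Conversely, if $\omega_0=0$ then $\Gamma$ is uniformly rectifiable, by Lemma \ref{lem:height} and Theorem \ref{thm:known}(c). So $D$ is bounded, and it is compact by (b).
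\end{proof}

\end{document}
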